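\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\rad}{\mathrm{rad}}

\begin{document}

\title[Deterministic computing with finite linear groups]{Adjoint modules and
deterministic computing with finite linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give deterministic polynomial-time algorithms to compute the order
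of a finite group $G\leq \GL(n,\Q)$ given by generators, to test
membership in $G$, and to find a presentation and a composition series
of $G$. The same holds over number fields. Beals and Babai solved these
problems by randomized algorithms in 1993; deterministic solutions were
known only under restrictions on the composition factors of $G$.
\end{abstract}

\maketitle

\section{Introduction}

Order and membership are the basic problems of computational group
theory. For permutation groups they can be solved in deterministic
polynomial time \cite{Seress}. For matrix groups there are two
obstacles: membership is undecidable in $\GL(4,\Z)$, and over finite
fields it involves discrete logarithms. Neither obstacle is present
for finite groups of matrices over a number field.

Let $G\leq\GL(n,\Q)$ be given by generators. Babai, Beals, and Rockmore
\cite{BBR} showed that finiteness of $G$ is decidable in deterministic
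polynomial time. If $G$ is finite, then the Las Vegas algorithms of
Beals and Babai \cite{BB} find $|G|$, test membership, and produce a
presentation in expected polynomial time. Deterministic algorithms for
these tasks are due to Luks \cite{Luks92} when $G$ is solvable, and to
Miyazaki \cite{Miyazaki} when the non-abelian composition factors of
$G$ are bounded. Later work, both theoretical \cite{Beals,BBS} and
practical \cite{DFO}, depends on random elements when the finite group
is unrestricted. To our knowledge, it has remained open whether the
order of a finite rational matrix group can be computed in
deterministic polynomial time.

This paper shows that it can. We prove that \emph{order, constructive
membership, a presentation, and a composition series are computable in
deterministic polynomial time for every finite matrix group over a
number field} (Theorem~\ref{main}). The degree $n$ is part of the input,
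and no oracle or unproved hypothesis is used. The proof depends on the
classification of finite simple groups. The polynomial has very large
degree, and we make no claim of practicality.

The method comes from the treatment of strong approximation by Detinko,
Flannery, and Hulpke \cite{DFH}, who in turn follow
\cite[Window~9]{LubotzkySegal}. They observe that the main kinds of
structure in a linear group (blocks, tensor factors, an ambient
algebraic group) show up in the adjoint module, and that the remaining
simple groups are controlled by lower bounds on representation degrees.
Since the adjoint module can be examined through enveloping algebras
modulo primes, this yields the primes at which a dense group has a small
congruence image. For a finite group, we put such primes to work. We
pass to the adjoint module a bounded number of times, and reduce modulo
every small prime. Some composition factor then leads to a permutation
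representation of $G$ of polynomial degree. In particular, a classical
composition factor is exposed in its own characteristic. No element of
special type has to be found, and this is what removes the need for
random elements.

Several other ideas are borrowed. Reduction to permutation groups is the
strategy of \cite{BB}, and the descent through commutators in
Section~\ref{5} is that of \cite{Luks92}. Guralnick and Tiep \cite{GT}
showed that small tensor powers detect the proper subgroups of a
classical group. Randomized algorithms that recover a group of Lie type
from an invariant product, or from a module of small degree, appear in
\cite{Ryba} and \cite{MOS}.

In Section~\ref{2} we locate a small quotient of a perfect group inside a
fixed tensor power. Section~\ref{3} deals with the case that this
quotient is a large simple group. Section~\ref{4} turns these results
into a procedure to construct permutation representations, and
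Section~\ref{5} gives the main algorithms.

We use the following conventions. Unless stated otherwise,
$G=\langle S\rangle$ is a finite subgroup of $\GL(n,\Z)$, and $V=\Z^n$.
Replacing each $g$ by $\mathrm{diag}(g,1)$, we assume that $n\geq 2$ and
that $V$ has a trivial direct summand. Thus $V^{\otimes i}$ is a direct
summand of $V^{\otimes j}$ for $i\leq j$. For a field $\F$ we write
$V_\F=V\otimes\F$. By Minkowski's lemma, reduction modulo $3$ is
injective on $G$, so $|G|<2^{2n^2}$. Every prime divisor of $|G|$ is at
most $n+1$. A module is \emph{non-trivial} if the group does not act as
the identity on it. If $W$ is a module then $\End(W)$ is the algebra of
all linear maps on $W$, with the group acting by conjugation. The
symbols $c_1,c_2$ denote absolute constants.

\section{Perfect groups and their tensor powers}\label{2}

In this section and the next, $Q$ is a non-trivial perfect subgroup of
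$G$. We show that a fixed tensor power of $V$ contains either a very
small modular representation of $Q$, or a representation of a simple
quotient of $Q$.

A $\C Q$-module has \emph{level} $j$ if each of its irreducible
constituents occurs in $V_\C^{\otimes j}$. A $Q$-set has level $j$ if its
permutation module does. Level $j$ implies level $j+1$, and levels add
under tensor products. Since $V_\C$ is self-dual, $\End(W)$ has level
$2j$ whenever $W$ has level $j$.

\begin{lemma}\label{reduce}
Let $\Lambda$ be a $\Z Q$-lattice such that $\Lambda\otimes\C$ has level
$j$, and let $\F$ be a field of characteristic $p>0$. Every composition
factor of $\Lambda\otimes\F$ is a composition factor of
$V_\F^{\otimes j}$. If $\Lambda$ is non-trivial then so is one of these
factors.
\end{lemma}
\begin{proof}
Every irreducible constituent of $\Lambda\otimes\Q$ occurs in
$V_\Q^{\otimes j}$. The first claim follows because, by the
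Brauer--Nesbitt theorem, the composition factors of a reduction do not
depend on the lattice. If all factors are trivial then $Q$ acts on
$\Lambda/p\Lambda$ as a $p$-group. The kernel of reduction modulo $p$ on
a finite subgroup of $\GL(\Lambda)$ is a $p$-group too. So $Q$ acts on
$\Lambda$ as a perfect $p$-group, i.e., trivially.
\end{proof}

\begin{lemma}\label{proj}
Let $W$ have level $j$, and fix a $Q$-invariant inner product on $W$. If
$Q$ permutes a set $\Delta$ of non-zero pairwise orthogonal subspaces of
$W$, then $\Delta$ has level $2j$.
\end{lemma}
\begin{proof}
The orthogonal projections onto the members of $\Delta$ are linearly
independent in $\End(W)$, and $Q$ permutes them as it permutes $\Delta$.
\end{proof}

\begin{lemma}\label{socle}
Let $H\neq 1$ be a quotient of $Q$ with no non-trivial abelian normal
subgroup, and let $T_1,\ldots,T_t$ be the simple factors of its socle.
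Suppose that $H$ has a faithful module $W$ of level $j$. Then the $Q$-set
$\{T_1,\ldots,T_t\}$ has level $4j$. If $Q$ acts trivially on this set,
then $T_1$ is a quotient of $Q$ with a non-trivial module of level $2j$.
\end{lemma}
\begin{proof}
The span of $T_i$ in $\End(W)$ is a $T_i$-module under conjugation. Let
$E_i$ be the sum of its non-trivial irreducible submodules. Then
$E_i\neq 0$ since $T_i$ is non-abelian, and $T_k$ centralizes $E_i$ for
$k\neq i$. As modules for the socle, distinct $E_i$ therefore have no
common constituent, so they are orthogonal. They are permuted in the same
way as the $T_i$, and Lemma~\ref{proj} gives the first claim.

If $H$ normalizes every $T_i$ then $H/(T_1\times\cdots\times T_t)$ embeds
in $\prod_i\Out(T_i)$, which is solvable by the Schreier conjecture.
Since $H$ is perfect, $H=T_1\times\cdots\times T_t$. Hence $Q$ acts on
$E_1$ through $T_1$.
\end{proof}

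\begin{theorem}\label{dichotomy}
At least one of the following holds.
\begin{itemize}
\item[{\rm (a)}] For some prime $p$, the $Q$-module
$V_{\F_p}^{\otimes 32}$ has a non-trivial composition factor with at most
$2n^2$ elements.
\item[{\rm (b)}] There is $N\unlhd Q$ such that $T=Q/N$ is non-abelian
simple and acts non-trivially on the fixed sublattice
$\Lambda=(V^{\otimes 16})^N$.
\end{itemize}
\end{theorem}
\begin{proof}
Assume that (b) is false; that is, no simple quotient of $Q$ has a
non-trivial module of level $16$. The group $H=Q/Z(Q)$ acts faithfully by
conjugation on the span $W$ of $Q$ in $\End(V_\C)$, and $W$ has level
$2$. Since $Q$ is perfect, $Z(H)=1$ by Gr\"un's lemma.

We first find a $Q$-set of level $8$ and size at most $2n^2$ on which $Q$
acts non-trivially. Suppose that $H$ has an abelian normal subgroup
$H_0\neq 1$. The characters of $H_0$ occurring in $W$ generate its
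character group, and $H_0$ is not central. So $H$ permutes the
eigenspaces of $H_0$ in $W$ non-trivially. There are at most $n^2$ of
these, and Lemma~\ref{proj} applies. If there is no such $H_0$ then we
use Lemma~\ref{socle}, noting that $t\leq\log_2|Q|<2n^2$.

Passing to an orbit and then to a system of blocks, we get a primitive
$Q$-set $\Delta$ of level $8$ with $2\leq|\Delta|\leq 2n^2$. Let $H_1$ be
the permutation group induced on $\Delta$.

Suppose that $H_1$ is of affine type, with $\Delta=\F_p^a$. The affine
functions on $\Delta$ modulo the constants form a composition factor of
$\F_p\Delta$ with $|\Delta|$ elements. It is non-trivial because $H_1$ is
non-abelian. Thus (a) holds by Lemma~\ref{reduce}.

Otherwise $H_1$ has no non-trivial abelian normal subgroup. By the
O'Nan--Scott theorem \cite[Chapter~4]{DM}, the number $t$ of simple
factors of its socle satisfies $2^t\leq|\Delta|$. Lemma~\ref{socle} with
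$j=8$ gives a non-trivial action of $Q$ on $t$ points that has level
$32$. Now (a) follows from Lemma~\ref{reduce} with $p=2$.
\end{proof}

\section{Invariant algebras of large simple groups}\label{3}

Let $T$ and $\Lambda$ be as in Theorem~\ref{dichotomy}(b). We call $T$
\emph{large} if $T\cong\Alt(m)$ with $m\geq 200$, or if $T$ is a
classical group whose natural module $M$ has dimension $m\geq 200$. In
the classical case $\F$ is the field of $M$ (the quadratic extension, if
$T$ is unitary), and $p$ is its characteristic. Orthogonal groups of odd
dimension in characteristic $2$ are treated as symplectic groups.

\begin{lemma}\label{sizes}
There is a constant $c_1$ such that $|\Out(T)|\leq n^{c_1}$, and
\begin{itemize}
\item[{\rm (i)}] $|T|\leq n^{c_1}$ if $T$ is not large;
\item[{\rm (ii)}] $m\leq n^{c_1}$ if $T$ is large and alternating;
\item[{\rm (iii)}] $|M|\leq n^{c_1}$ if $T$ is large and classical.
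\end{itemize}
\end{lemma}
\begin{proof}
We have $|\Out(T)|=O(\log|T|)$ by \cite[Section~5.1]{KL}. The group $T$
has a non-trivial complex representation of degree at most $n^{16}$. The
least such degree is $m-1$ for $\Alt(m)$, $m\geq 6$. By
\cite{LandazuriSeitz}, it is at least $q^{\epsilon l}$ for a simple group
of Lie type of rank $l$ over $\F_q$, where $\epsilon>0$ is absolute. The
claims follow from the classification of finite simple groups.
\end{proof}

For the rest of this section $T$ is large. We attach to $T$ an algebra
$B$ on which it acts by automorphisms, an invariant linear form $\t$ on
$B$, and a submodule $L_1$ of $B$.

If $T=\Alt(m)$, let $p$ be a prime divisor of $m-1$ and let $\F=\F_p$.
Take $B=\F^m$ with pointwise multiplication, let $\tr$ be the sum of the
coordinates, and let $L_1=\ker(\tr)$.

If $T$ is classical, take $B=\End(M)$ with the usual trace. In the
symplectic and orthogonal cases we identify $B$ with $M\otimes M$ by means
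of the invariant bilinear form $\beta$.\begin{itemize}
\item If $T$ is linear or unitary, $L_1$ consists of the matrices of trace
zero.
\item If $p$ is odd, $L_1$ consists of the symmetric tensors for symplectic
$T$, and of the skew-symmetric tensors for orthogonal $T$.
\item If $p=2$ and $T$ is symplectic or orthogonal, $L_1$ is the kernel of
$\beta\colon\Lambda^2M\to\F$. Here $\Lambda^2M$ is embedded in $M\otimes M$
by $u\wedge v\mapsto u\otimes v+v\otimes u$.
\end{itemize}
In every case put $L=L_1/(L_1\cap\F 1_B)$. This is an absolutely
irreducible $\F T$-module \cite[Sections~5.3, 5.4]{KL}.

We need the following description of the adjoint module \cite{Hiss}. Let
$T$ be classical, and let $\mathbf{G}$ be the corresponding simply
connected algebraic group over $\bar\F$. Then $L\otimes\bar\F$ is the only
non-trivial composition factor of the Lie algebra $\mathfrak{g}$ of
$\mathbf{G}$, with one exception. If $T$ is symplectic and $p=2$ then there
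is one more, a Frobenius twist of $M\otimes\bar\F$.

\subsection{Occurrence of the module}

\begin{proposition}\label{occurs}
Either $L$ is a composition factor of the $\F Q$-module
$V_\F^{\otimes 96}$, or $T$ is symplectic, $p=2$, and $M$ is such a factor.
\end{proposition}
\begin{proof}
Suppose that $T$ is classical. By Lemma~\ref{reduce},
$V_{\bar\F}^{\otimes 16}$ has a non-trivial composition factor $X$ that is
a $T$-module. Its dual is also a composition factor, so every composition
factor of $\End(X)$ occurs in $V_{\bar\F}^{\otimes 32}$.

By Steinberg's restriction and tensor product theorems \cite{Steinberg},
$X$ extends to a $\mathbf{G}$-module $X_0^{[i]}\otimes X_1$, where
$X_0^{[i]}$ is a Frobenius twist of a non-trivial restricted irreducible
module $X_0$. Thus $\End(X_0)^{[i]}$ is a submodule of $\End(X)$. The Lie
algebra $\mathfrak{g}$ acts irreducibly on $X_0$ (Curtis's theorem), so its
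image in $\End(X_0)$ does not consist of scalars. This image is therefore a
non-trivial $\mathbf{G}$-module. As $\mathbf{G}$ is perfect, it has a
non-trivial composition factor.

Hence a Frobenius twist of $L\otimes\bar\F$, or of $M\otimes\bar\F$ in the
exceptional case, is a composition factor of $V_{\bar\F}^{\otimes 32}$. The
latter module is defined over $\F_p$, so we may drop the twist. Since $L$
and $M$ are absolutely irreducible, we may also descend to $\F$.

Now let $T=\Alt(m)$. Put $W=\Lambda\otimes\mathbb{R}$, let $u$ be the
$3$-cycle $(1,2,3)$, and let $w$ be the image of $u+u^{-1}$ in $\End(W)$.
Since $\Alt(4)$ acts faithfully on $W$, its absolutely irreducible module of
degree $3$ occurs in $W$. On that module $w$ has eigenvalues $2,-1,-1$.
Hence $w$ is not fixed by $T$. It is fixed by the stabilizer of the set
$\{1,2,3\}$, which is a maximal subgroup. So the orbit $\{w_\delta\}$ of $w$
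is indexed by the $3$-subsets $\delta$ of $\{1,\ldots,m\}$.

We use the usual argument for sets with few distances \cite{DGS}. An
invariant inner product $(w_\delta,w_{\delta'})$ depends only on
$|\delta\cap\delta'|$, and is less than $(w,w)$ if $\delta\neq\delta'$.
Choose a polynomial $f$ of degree at most $3$ that is $1$ at $(w,w)$ and $0$
at the other values. The vectors
\[
(1,\ w_\delta,\ w_\delta^{\otimes 2},\ w_\delta^{\otimes 3})\in
\textstyle\bigoplus_{i=0}^3\End(W)^{\otimes i}
\]
have Gram matrix $\big(f((w_\delta,w_{\delta'}))\big)$, the identity, for a
suitable bilinear form. So they are linearly independent. As $\End(W)$ has
level $32$, the action on $3$-subsets has level $96$. Its permutation module
contains $\C^m$, so Lemma~\ref{reduce} applies to the lattice $\Z^m$.
\end{proof}

\subsection{Recovering the algebra}

The next two lemmas show that $B$ can be rebuilt from the abstract module
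$L$ by a search of polynomial size.

\begin{lemma}\label{onto}
There is a surjective $\F T$-homomorphism $\pi\colon L^{\otimes 8}\to B$.
\end{lemma}
\begin{proof}
If $T$ is alternating then $L=L_1$, and we let $\pi$ be multiplication. Its
image contains $(b_1-b_2)^7(b_1-b_3)=b_1$, where $b_1,\ldots,b_m$ is the
standard basis. So $\pi$ is onto.

If $T$ is classical, define
\[
\pi(x_1\otimes\cdots\otimes x_8)=[x_1,x_2][x_3,x_4][x_5,x_6][x_7,x_8].
\]
This makes sense because a ring commutator $[x,x']$ depends only on $x$ and
$x'$ modulo scalars. To prove surjectivity we may extend the field to
$\bar\F$. Let $C$ be the span of the commutators of elements of $L_1$, and
let $E_{ij}$ denote matrix units. In the linear and unitary cases $C$
contains all $E_{ij}$ with $i\neq j$, so $C^4=B$.

In the other cases, index a standard basis of $M$ by
$\pm1,\ldots,\pm\lfloor m/2\rfloor$, together with $0$ if $m$ is odd. For
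$|i|\neq|j|$, the space $L_1$ contains an element
$e_{ij}=E_{ij}+a_{ij}E_{-j,-i}$ with $a_{ij}\neq0$. If $|i|,|j|,|k|$ are
distinct then
\[
e_{ij}e_{jk}=E_{ik},\qquad e_{jk}e_{ij}=a_{ij}a_{jk}E_{-k,-i}.
\]
By these identities, $C$ contains elements of the same shape as the
$e_{ik}$. Applying the first identity to those elements, we see that
$E_{ik}\in C^2$ whenever $|i|\neq|k|$. Thus $C^4$ contains every
$E_{ik}=E_{ij}E_{jk}$.
\end{proof}

\begin{lemma}\label{forms}
For $k\leq24$, the space of $T$-invariant linear forms on $L^{\otimes k}$
has dimension at most $192^{48}$.
\end{lemma}
\begin{proof}
We find a spanning set of $L$ and a subspace $L_0\leq L$ of dimension at
most $192^2$ such that every $k$-tuple from the spanning set is moved into
$L_0$ by some element of $T$. An invariant form is then determined by its
restriction to $L_0^{\otimes k}$.

For alternating $T$, take the vectors $b_i-b_j$, and let $L_0$ consist of
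the vectors in $L$ supported on the first $48$ points.

For classical $T$, the space $L_1$ contains a non-scalar matrix of rank at
most $2$. By irreducibility, the images of its conjugates span $L$. Given
$k$ of these conjugates, let $I$ be the sum of their images in $M$, and let
$J$ be the intersection of their kernels. Then $\dim I\leq48$ and
$\dim M/J\leq48$. We choose a fixed decomposition $M=M_0\oplus M_1$ with
$\dim M_0\leq192$, and move $I$ and $J$ so that $I\leq M_0$ and
$J\geq M_1$. The image of $L_1\cap\End(M_0)$ then serves as $L_0$.

In the linear case, take $\dim M_0=96$. The space $J$ has a subspace of
codimension $96$ in $M$ that meets $I$ trivially, and this subspace has a
complement containing $I$. The special linear group is transitive on such
decompositions.

In the other cases, let $M_0$ be an orthogonal sum of $96$ hyperbolic
planes, and let $M_1=M_0^\perp$. The space $I+J^\perp$ has dimension at most
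$96$, so it is isometric to a subspace of $M_0$. By Witt's theorem an
isometry of $M$ moves it into $M_0$. Since $\dim M_1\geq8$, we can follow
this by an isometry of $M_1$ so that the product lies in the quasisimple
classical group.
\end{proof}

\begin{corollary}\label{algebra}
Let $U=L^{\otimes8}$. There are an invariant symmetric bilinear form $\tau$
and an invariant trilinear form $\kappa$ on $U$ with the following property.
Both forms pass to $\bar U=U/\rad(\tau)$, and the rule
\begin{equation}\label{product}
\tau(xx',x'')=\kappa(x,x',x'')\qquad(x,x',x''\in\bar U)
\end{equation}
makes $\bar U$ an algebra that is $T$-isomorphic to $B$. Every primitive
idempotent $x$ of $\bar U$ satisfies $1<|Tx|<|T|$ and $|Tx|\leq n^{2c_1}$.
\end{corollary}
\begin{proof}
Pull back the forms $\tr(bb')$ and $\tr(bb'b'')$ along $\pi$. The first is
non-degenerate on $B$, so $\rad(\tau)=\ker\pi$. A primitive idempotent of
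$B$ is a standard basis vector or a matrix of rank $1$. It is not fixed by
$T$, and its orbit has size $m$ or at most $|M|^2$, respectively. This is
less than $|T|$ since $m\geq200$. Lemma~\ref{sizes} gives the last bound.
\end{proof}

\section{Constructing permutation representations}\label{4}

From now on, `polynomial time' means deterministic time polynomial in the
bit length of the input. Each element of $G$ that we construct is kept
together with a straight-line program (SLP) for it in $S$.

\subsection{Preliminaries}\label{prelim}

We use the following known algorithms.
\begin{itemize}
\item[(A1)] Given generators of a subgroup of $\GL(n,\Q)$, one can decide in
polynomial time whether it is finite, and if so conjugate it into
$\GL(n,\Z)$ \cite{BBR}.
\item[(A2)] For a permutation group, one can compute the order, a
presentation, and a composition series in polynomial time, and test
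membership, obtaining an SLP for each member \cite{Luks87,Seress}.
\item[(A3)] The tasks in (A2) can be done for a solvable subgroup of
$\GL(n,\F_3)$, in time polynomial in the input length and the largest prime
divisor of the group order \cite{Luks92}. Hence they can be done in
polynomial time for every solvable subgroup of $G$.
\item[(A4)] For an associative algebra over a finite field $\F$, one can
compute the radical, a composition series of a given module, and (if the
algebra is semisimple) a primitive idempotent, in time polynomial in the
input length and $|\F|$ \cite{Ronyai}.
\end{itemize}
If $G$ acts on a set $\Omega$, then evaluating in $G$ the relators supplied
by (A2) gives elements whose normal closure is the kernel of the action. We
call these \emph{normal generators} of the kernel.

The following fact (cf.~\cite{BBR}) allows us to evaluate SLPs in polynomial
time.

\begin{lemma}\label{entries}
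The entries of all elements of $G$ have bit length bounded by a polynomial
in the length of $S$.
\end{lemma}
\begin{proof}
The $\Q$-span of $G$ has a basis $g_1,\ldots,g_d$ of words in $S$ of length
less than $n^2$. It is a semisimple algebra, so its trace form is
non-degenerate. The coordinates $a_i$ of $g\in G$ are thus the unique
solution of $\sum_ia_i\tr(g_ig_j)=\tr(gg_j)$, $1\leq j\leq d$. All these
traces are integers of absolute value at most $n$. By Cramer's rule,
$|a_i|\leq d!\,n^d$.
\end{proof}

\subsection{Annihilators}\label{ann}

Let $y\in G$ and let $Q=\langle y\rangle^G$ be its normal closure. Fix a
finite field $\F$. Put $Y=V_\F^{\otimes2304}$, where $2304=96\cdot24$, and
let $A$ be the span of $Q$ in $\End(Y)$. Then $G$ acts on the algebra $A$ by
conjugation.

We do not have generators of $Q$, but we can compute $A$, as in
\cite[Section~3.1.2]{DFH}. Start with the identity. Repeatedly multiply by
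$y$ and conjugate by elements of $S$, keeping each new element whose image
in $\End(Y)$ is linearly independent of those kept before. This stops with
$q_1,\ldots,q_D\in Q$. Their span is closed under conjugation by $G$ and
multiplication by $y$, so it is $A$.

Every subquotient of the $Q$-module $V_\F^{\otimes j}$, $j\leq2304$, is an
$A$-module. Its submodules are therefore determined by the $q_i$. So are its
invariant linear forms: if $q\in Q$ equals $\sum a_iq_i$ in $A$, then
$\sum a_i=1$ because $Y$ has a trivial summand.

For a vector $x$ in an $A$-module, let $\Ann(x)=\{a\in A\mid ax=0\}$. This
left ideal satisfies $q\Ann(x)q^{-1}=\Ann(qx)$ for $q\in Q$. The point of
passing from $x$ to $\Ann(x)$ is that the whole of $G$ acts on the left
ideals of $A$.

\begin{lemma}\label{orbit}
Suppose that $Q$ is perfect. Let $x$ be a non-zero vector in an $A$-module
$X$, and let $\Omega$ be the $G$-orbit of $\Ann(x)$.
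\begin{itemize}
\item[{\rm (i)}] If $X$ is irreducible and non-trivial, then $Q$ acts
non-trivially on $\Omega$, and $|\Omega|\leq|X|\dim A$.
\item[{\rm (ii)}] If $Q$ acts on $X$ through a non-abelian simple group
$T=Q/N$, then $|\Omega|\leq2n^2|\Out(T)|\,|Tx|$. If moreover
$1<|Tx|<|T|$, then $Q$ acts non-trivially on $\Omega$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Each member of $\Omega$ is the annihilator of a vector in an irreducible
$A$-module of size $|X|$. There are at most $\dim A$ such modules, which
gives the bound. If $Q$ fixes the maximal left ideal $\Ann(x)$, then this
ideal is two-sided. So $A/\Ann(x)$ is a finite division ring, hence a field,
and $Q$ acts on $X$ as an abelian group. This is impossible.

(ii) If $N$ has $k$ conjugates in $G$ then $T^k$ is a quotient of $Q$, so
$k\leq2n^2$. Thus the elements of $N_G(N)$ inducing inner automorphisms on
$T$ form a subgroup $G_1$ of index at most $2n^2|\Out(T)|$ in $G$. Let $I$ be
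the ideal of $A$ generated by all $u-1$, $u\in N$. Then $I\subseteq\Ann(x)$,
and $A/I$ is spanned by the image of $T$. So each element of $G_1$ acts on
$A/I$ as some element of $Q$ does. Hence the $G_1$-orbit of $\Ann(x)$ is
$\{\Ann(qx)\mid q\in Q\}$, and the bound follows.

An element $q$ fixes $x$ if and only if $q-1\in\Ann(x)$. So if $Q$ fixes
$\Ann(x)$, then all points of $Tx$ have the same stabilizer in $T$. This
stabilizer is normal, whence $|Tx|$ is $1$ or $|T|$.
\end{proof}

\subsection{The search}

The following procedure depends on a sufficiently large absolute constant
$c_2$.

\medskip

\noindent{\tt FindAction}$(y)$

\smallskip

\noindent Input: $y\in G$.

\noindent Output: a $G$-set of size at most $n^{c_2}$ on which $y$ acts
non-trivially, or {\tt fail}.

\smallskip

\noindent For each finite field $\F$ of size at most $n^{c_2}$, carry out
Steps 1--4.
\begin{itemize}
\item[1.] Compute $A$ and $q_1,\ldots,q_D$ for $Q=\langle y\rangle^G$.
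\item[2.] Compute the composition factors $X$ of the $Q$-module
$V_\F^{\otimes96}$. Start a list containing one non-zero vector from each.
\item[3.] For each $X$, compute the spaces of $Q$-invariant bilinear and
trilinear forms on $U=X^{\otimes8}$. If both have dimension at most
$192^{48}$, run through all pairs $(\tau,\kappa)$ from these spaces. Whenever
$\tau$ is symmetric, $\kappa$ passes to $\bar U=U/\rad(\tau)$, and
\eqref{product} makes $\bar U$ a non-zero semisimple associative algebra, add
one primitive idempotent of $\bar U$ to the list.
\item[4.] For each $x$ in the list, enumerate the $G$-orbit of $\Ann(x)$,
abandoning it if it exceeds $n^{c_2}$ points. If an orbit is completed and
$y$ acts non-trivially on it, return that orbit.
\end{itemize}
If no orbit has been returned, return {\tt fail}.

\medskip

\begin{proposition}\label{find}
{\tt FindAction} runs in polynomial time. For a suitable $c_2$, it does not
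fail when $\langle y\rangle^G$ is non-trivial and perfect.
\end{proposition}
\begin{proof}
The number of fields, their sizes, and the dimensions of all modules are
bounded by fixed powers of $n$. Step~3 examines at most
$|\F|^{2\cdot192^{48}}$ pairs for each $X$. The modules $\bar U$ and
$X^{\otimes k}$, $k\leq24$, are subquotients of $Y$, so Section~\ref{ann}
applies to them. Every step is therefore linear algebra or a call to (A4).

Let $Q=\langle y\rangle^G$ be non-trivial and perfect. The kernel of an
action of $G$ is normal, so $y$ acts non-trivially whenever $Q$ does. It is
enough to show that, for some field of polynomial size, the list contains a
vector $x$ for which the orbit of $\Ann(x)$ has polynomial size and is not
fixed pointwise by $Q$. Here all polynomials are in $n$, and are absolute.

If Theorem~\ref{dichotomy}(a) holds, then Step~2 over $\F_p$ supplies $x$,
by Lemma~\ref{orbit}(i). So let $T$ be as in Theorem~\ref{dichotomy}(b).

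Suppose that $T$ is not large. By Lemma~\ref{reduce}, some non-trivial
composition factor of $V_{\F_2}^{\otimes96}$ is a $T$-module. Let $x$ be the
vector chosen from it in Step~2. The action of $Q$ is non-trivial by
Lemma~\ref{orbit}(i), and the orbit is short by Lemmas~\ref{orbit}(ii) and
\ref{sizes}.

Suppose that $T$ is large, and take the field $\F$ of Section~\ref{3}; its
size is at most $n^{c_1}$. By Proposition~\ref{occurs}, one of the factors
$X$ is isomorphic to $M$ or to $L$. If $X\cong M$ then Step~2 supplies $x$,
by Lemmas~\ref{orbit}(i) and \ref{sizes}. If $X\cong L$ then, by
Lemma~\ref{forms}, Step~3 runs through all pairs of invariant forms. It meets
the pair in Corollary~\ref{algebra}, and the resulting idempotent is as
required by Lemma~\ref{orbit}(ii).
\end{proof}

\section{The main algorithms}\label{5}

We now construct an action of $G$ whose kernel is solvable. This reduces our
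problems to (A2) and (A3).

\subsection{Descent to a perfect subgroup}

{\tt FindAction} need only succeed for a perfect normal subgroup, and we
cannot yet test perfectness. The next procedure gets around this.

\medskip

\noindent{\tt Descend}$(y,R)$

\smallskip

\noindent Input: generators of a solvable subgroup $R\unlhd G$, and
$y\in G\setminus R$.

\noindent Output: a solvable normal subgroup of $G$ properly containing $R$,
or an element of $[Q,Q]\setminus R$, where $Q=\langle y\rangle^G$.

\smallskip

\begin{itemize}
\item[1.] $\mathcal{Y}:=\{y\}$.
\item[2.] If $z^s\in\langle R,\mathcal{Y}\rangle$ for all
$z\in\mathcal{Y}$ and $s\in S$, return $\langle R,\mathcal{Y}\rangle$.
Otherwise choose $z^s\notin\langle R,\mathcal{Y}\rangle$.
\item[3.] If some group commutator $[z^s,z']$ with $z'\in\mathcal{Y}$ is not
in $R$, return it. Otherwise add $z^s$ to $\mathcal{Y}$ and go to Step~2.
\end{itemize}

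\medskip

The group $\langle R,\mathcal{Y}\rangle/R$ is abelian throughout, so every
membership test is covered by (A3). Each new element of $\mathcal{Y}$ at
least doubles the order of this group. Thus {\tt Descend} gives the stated
output in polynomial time.

\subsection{Order and membership}

Our main procedure follows.

\medskip

\noindent{\tt ActionWithSolvableKernel}

\smallskip

\noindent Input: a generating set $S$ of a finite group $G\leq\GL(n,\Z)$.

\noindent Output: a $G$-set $\Omega$, and generators of its kernel $K$, which
is solvable.

\smallskip

\begin{itemize}
\item[1.] $\Omega:=\emptyset$ and $R:=1$.
\item[2.] Compute normal generators of the kernel $K$ of $G$ on $\Omega$. If
they all lie in $R$, return $\Omega$ and their normal closure. Otherwise let
$y_0$ be one that is not in $R$.
\item[3.] For $i=1,\ldots,2n^2$, call {\tt Descend}$(y_{i-1},R)$. If it
returns a subgroup, replace $R$ by this subgroup and go to Step~2. Otherwise
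let $y_i$ be the element returned.
\item[4.] Call {\tt FindAction}$(y_i)$ for $i=0,\ldots,2n^2$. Replace
$\Omega$ by its disjoint union with one of the sets returned, and go to
Step~2.
\end{itemize}

\medskip

\begin{proposition}\label{kernel}
{\tt ActionWithSolvableKernel} returns the stated output in polynomial time,
and $|\Omega|\leq2n^{c_2+2}$.
\end{proposition}
\begin{proof}
Suppose that Step~4 is reached, and put $Q_i=\langle y_i\rangle^G$. These
subgroups of $K$ are non-trivial, and $Q_{i+1}\leq[Q_i,Q_i]$. Since
$|G|<2^{2n^2}$, we have $Q_{i+1}=Q_i$ for some $i$, and this $Q_i$ is
perfect. By Proposition~\ref{find}, at least one call in Step~4 succeeds.
Whichever set is chosen, some $y_i\in K$ acts non-trivially on it.

Hence each return to Step~2 is preceded by a proper increase of $R$ or a
proper decrease of $K$. Each of these happens fewer than $2n^2$ times. This
bounds $|\Omega|$, the number of generators of $R$, and the lengths of all
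SLPs. By Lemma~\ref{entries} and Proposition~\ref{find}, every round takes
polynomial time.

At termination $K\leq R$, so $K$ is solvable. We get generators of $K$ from
its normal generators by adding conjugates under $S$ until nothing new
appears. This takes place inside $R$, where (A3) applies.
\end{proof}

\begin{theorem}\label{main}
There are deterministic polynomial-time algorithms that, given a number
field $E$ and a generating set $S$ of a finite group $G\leq\GL(n,E)$,
\begin{itemize}
\item[{\rm (i)}] compute $|G|$;
\item[{\rm (ii)}] decide whether a given $x\in\GL(n,E)$ is in $G$, and if so
write $x$ as an SLP in $S$;
\item[{\rm (iii)}] compute a presentation and a composition series of $G$.
\end{itemize}
Here $E$ is specified by the minimal polynomial of a primitive element.
\end{theorem}
\begin{proof}
Restricting scalars to $\Q$ and applying (A1), we may assume that
$G\leq\GL(n,\Z)$, for a new $n$. We transform $x$ in the same way. Let
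$\Omega$ and $K$ be as in Proposition~\ref{kernel}, and let $G^\Omega$ be the
induced permutation group. Then $|G|=|G^\Omega|\,|K|$, and the factors are
found by (A2) and (A3).

For (ii), reject $x$ unless it is in $\GL(n,\Z)$. The points of $\Omega$ are
subspaces of algebras $\End(Y)$, on which $x$ acts by conjugation. Reject $x$
unless it preserves each $G$-orbit in $\Omega$ and induces an element of
$G^\Omega$. Otherwise (A2) gives $g\in G$ inducing the same permutation. Use
(A3) to look for $k\in K$ such that $k\equiv g^{-1}x$ modulo $3$. As
reduction modulo $3$ is injective on $G$, we have $x\in G$ if and only if
such a $k$ exists and $x=gk$. We also have SLPs for $g$ and $k$.

For (iii), take a presentation of $K$ and lift a presentation of $G^\Omega$.
By (A3), the values of the lifted relators, and the conjugates of the
generators of $K$, can be written as SLPs in the generators of $K$. These
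data form the usual presentation of an extension. A composition series of $K$
followed by the preimage of one for $G^\Omega$ is a composition series of
$G$.
\end{proof}

\subsection{Consequences}

\begin{corollary}
For finite matrix groups over number fields, the following can be done in
deterministic polynomial time: testing containment and normality of
subgroups, computing normal closures and the derived series, and deciding
whether a map from $S$ to a set of invertible matrices extends to a
homomorphism.
\end{corollary}
\begin{proof}
All but the last are standard applications of membership testing, since
subgroup chains have polynomial length. A map $s\mapsto s'$ extends to a
homomorphism if and only if the matrices $\mathrm{diag}(s,s')$ generate a
finite group of order $|G|$.
\end{proof}

The theorem also applies to some infinite groups, including the
crystallographic groups written in a lattice basis.

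\begin{corollary}
Let $\Gamma\leq\Q^n\rtimes\GL(n,\Q)$ be given by generators, and suppose that
its image $G$ in $\GL(n,\Q)$ is finite. Then membership in $\Gamma$ is
decidable in deterministic polynomial time.
\end{corollary}
\begin{proof}
By (A1) and a rescaling, we may assume that
$\Gamma\leq\Z^n\rtimes\GL(n,\Z)$. By Lemma~\ref{entries}, each step of an SLP
in $\Gamma$ adds only polynomially many bits to the translation part. So we
can evaluate in $\Gamma$ the relators of a presentation of $G$ on the given
generators. Their values generate the translation subgroup $\Gamma_0$ as a
$\Z G$-module.

We find $\Gamma_0$ by adding images of these vectors under $G$, one at a
time, until the lattice is invariant under the generators. All vectors have
polynomial bit length, and each addition raises the rank or at least halves
the covolume. Thus there are polynomially many additions. Given an affine map
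$x$, Theorem~\ref{main}(ii) either rejects its linear part or yields
$g\in\Gamma$ with the same linear part. Then $x\in\Gamma$ if and only if
$g^{-1}x\in\Gamma_0$.
\end{proof}

\begin{remark}
Characteristic zero is essential to our proof. Proposition~\ref{occurs}
reduces $V$ modulo the defining characteristic of $T$, and this is not
possible for a group given over a finite field of another characteristic. We
have not tried to minimize the tensor exponents.
\end{remark}

\end{document}
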